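\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\mm}{\mu_{\min}}
\newcommand{\wC}{\widetilde{C}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\coker}{coker}

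\title{Weyl groups and the classification of Prymian integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Galois cover of curves, together with an irreducible rational representation of its group, determines a generalized Prym variety. In this article we classify non-isotrivial integrable systems fibred by such varieties when the covers are sufficiently ramified. For representations of rank at least two, we show that the group is a Weyl group, up to diagram automorphisms, and that the base curve is constant. If this curve has genus at least two, every algebraic system is, up to isogeny, a stratum of a meromorphic Hitchin system. In lower genus, under an algebraicity assumption, the only other possibilities are the multiplicative and elliptic analogues.

For double covers we prove a converse to the construction of Markushevich--Tikhomirov: a Lagrangian fibration over $\PP^n$ by Prym varieties of double covers with at least eight branch points, degenerating mildly in codimension one, comes from a K3 surface with an anti-symplectic involution.
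\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and motivation}

The general fibre of the Hitchin system of a reductive group is, up to isogeny, a generalized Prym variety \cite{hitchin, faltings, donagi}. It is built from a Galois cover of the base curve, whose group is the Weyl group, and from the cocharacter lattice. The same holds for the meromorphic Hitchin systems of \cite{bottacin, markman}, for Sklyanin systems \cite{HM2}, and for moduli of principal bundles on elliptic K3 surfaces \cite{HM1}.

A second source of Prymian integrable systems is the construction of Markushevich--Tikhomirov \cite{MT}, extended in \cite{ASF, matteini}. Here one takes the Prym varieties of invariant curves on a K3 surface with an anti-symplectic involution. Sawon \cite{sawon2} compared the two sources, and Sawon--Shen \cite{SS} and Franco \cite{franco} proved that the compact systems degenerate into subsystems of Hitchin systems.

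Generalized Prym varieties, however, are defined for every finite group and every lattice on which it acts. This raises two questions. Why do Weyl groups appear? And do the constructions above exhaust the integrable systems fibred by Prym varieties?

The closest earlier work is that of Hurtubise--Markman \cite{HM1}, which builds on Hurtubise's study of Jacobians \cite{hurtubise}. They attach to a Prymian system a vector-valued $2$-form on the family of curves, and \emph{assume} that it satisfies a quadratic equation, the rank $2$ condition. Its leaf space is then a germ of a variety containing the curves. If the lattice has rank at least two, they deduce under further genericity assumptions that the base curve is constant. These results are local on the base. On the global side, Sawon \cite{sawon1} conjectured that Lagrangian fibrations by Jacobians of integral Gorenstein curves are Beauville--Mukai systems. He proved this under a bound on the degree of the discriminant, extending a theorem of Markushevich \cite{markushevich}. We are not aware of a global classification for Prym varieties.

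\subsection{Main results}

Let $W \neq 1$ be a finite group acting faithfully on a lattice $\Lambda$ of rank $r$, with $\Lambda_\QQ$ irreducible. We consider non-isotrivial integrable systems whose fibres are isogenous to the Prym varieties of $W$-covers of curves of genus $g$. We measure the ramification of a cover by its \emph{level} [Section \ref{sc covers}], and set
\[
m(g) := \max\{3g,\, g+3\}.
\]
The level is large as soon as every non-trivial Galois subcover has many branch points [Lemma \ref{lm many}]. Smooth cameral covers of an ordinary Hitchin system have level at least $m(g)$ when $g \geq 4$.

Suppose that $r \geq 2$ and that the level is at least $m(g)$. We first show that $W$ lies between the Weyl group and the automorphism group of a root system spanning $\Lambda_\QQ$. Moreover, the rank $2$ condition holds automatically and the base curve $C$ is constant [Theorem \ref{tm local}]. In particular, groups without reflections never occur, and neither do non-real or non-crystallographic reflection groups.

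Our main result concerns algebraic systems of level at least $m(g)+k$, where $k$ is the number of branch points that do not move. We prove that such a system is additive, multiplicative or elliptic: its curves map equivariantly to $\Gg \otimes \Lambda$, for a one-dimensional algebraic group $\Gg$ over $\CC(C)$, and this map induces the symplectic structure [Theorem \ref{tm trichotomy}]. For $g \geq 2$ only the additive case occurs, and we obtain a converse to abelianization [Theorem \ref{tm hitchin}]:
\begin{quote}
\emph{If $g \geq 2$, then, up to isogeny and \'etale localization on the base, the system is an equigeneric stratum of a meromorphic Hitchin system with fixed polar part, possibly twisted by diagram automorphisms.}
\end{quote}
We assume no Lax representation, no $\CC^*$-action and no condition at infinity. If the system compactifies to a symplectic variety, then it comes from an elliptic K3 or abelian surface [Corollary \ref{co compact}].

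When $r=1$ we deal with double covers. With at least eight branch points the rank $2$ condition is again automatic [Proposition \ref{pr rank one}]. We then prove the analogue of Sawon's conjecture for these Prym varieties: a Lagrangian fibration over $\PP^n$ with mild degenerations in codimension one comes from the Markushevich--Tikhomirov construction [Theorem \ref{tm MT}]. The theorem also covers fewer branch points, including the \'etale covers of \cite{ASF}, provided that the Prym-canonical curves are embedded and the general one satisfies Green's property $(N_1)$.

The results have three limitations. We do not treat covers of small level. For $g \leq 1$, with fewer than $3-2g$ fixed branch points, we assume that the trivialization of the base curve given by Theorem \ref{tm local} is algebraic. Finally, the global result for $r=1$ has a hypothesis on singular fibres, modelled on that of \cite{sawon1}.

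\subsection{Outline of the paper}

Section \ref{sc prelim} introduces the level of a cover and the $2$-form of a Prymian system. In Section \ref{sc local} we combine the cubic condition of Donagi--Markman \cite{DM} with Butler's theorem on kernel bundles \cite{butler} to determine the Kodaira--Spencer map, and we deduce the local structure. In Section \ref{sc algebraic} we show that the $2$-form is essentially unique, while any Albanese variety of the appropriate type produces such forms. Comparing the two statements gives the trichotomy. Section \ref{sc compact} treats compact systems of double covers.

\section{Generalized Prym varieties and their integrable systems}
\label{sc prelim}

\subsection{Galois covers and their level}
\label{sc covers}

We work over $\CC$. Fix $W$ and $\Lambda$ as above, set $\hh = \Lambda \otimes \CC$, and choose an invariant positive definite integral form $(\,,)$ on $\Lambda$. Note that $\hh^W = 0$.

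For a vector bundle $E$ on a curve $C$ of genus $g$, let $\mm(E)$ be the least slope of a non-zero quotient, with $\mm(0) = \infty$. This invariant is additive under tensor products, and $\mm(E) \geq \mm(E')$ if $E' \subset E$ has full rank. If $\mm(E) > 2g-2$ then $H^1(E) = 0$, and if $\mm(E) > 2g-1$ then $E$ is globally generated.

\begin{lemma} \label{lm butler}
Suppose that $\mm(E) > 2g$, and let $M_E$ be the kernel of $H^0(E) \otimes \Oo_C \to E$. Then $\mm(M_E) > -2$. Hence $H^0(E) \otimes H^0(E') \to H^0(E \otimes E')$ is surjective whenever $\mm(E') \geq 2g$.
\end{lemma}

\begin{proof}
If $E$ is semistable of slope $\mu > 2g$, then $M_E$ is semistable of slope $-\mu/(\mu-g) > -2$ by \cite[Theorem 1.2]{butler}; for $g=0$ this is elementary. In general, $M_E$ is an iterated extension of the kernel bundles of the Harder--Narasimhan factors of $E$. The last claim holds because $H^1(M_E \otimes E') = 0$.
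\end{proof}

Let $q : \wC \to C$ be a $W$-Galois cover of smooth connected projective curves, with reduced branch divisor $\Delta$. For a complex representation $U$ of $W$, set
\[
E_U := (q_* K_{\wC} \otimes U)^W, \qquad Q := (q_* K_{\wC}^2)^W = K_C^2(\Delta).
\]
Near a point with stabilizer of order $m>1$, choose coordinates with $x = z^m$. Write $U = \bigoplus_{j=1}^m U_j$, where $U_j z^j$ is invariant under the stabilizer, so that $U_m$ is the fixed subspace. Then $E_U$ is freely generated by the spaces $U_j\, z^j\, dz/z$, and $Q$ is generated by $z^m (dz/z)^2$. Comparing generators, we get inclusions of full rank
\begin{equation} \label{eq inclusion}
E_{U \otimes U'} \otimes K_C \subset E_U \otimes E_{U'}.
\end{equation}
We define the \emph{level} of the cover as
\[
\ell := \min \{ \mm(E_U) : U \text{ irreducible and non-trivial} \}.
\]

\begin{lemma} \label{lm many}
Let $\ell_0 \geq g$ be an integer. Suppose that $\wC/W' \to C$ has at least $2|W|(\ell_0 - g+1)$ branch points for every proper normal subgroup $W' \subset W$. Then $\ell \geq \ell_0$.
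\end{lemma}

\begin{proof}
Suppose that $\mm(E_U) < \ell_0$. Dividing by the kernel of $U$, we may assume that $U$ is faithful. By duality, $(q_*\Oo \otimes U^*)^W = E_U^* \otimes K_C$ has a subbundle of slope greater than $2g-2-\ell_0$. By Riemann--Roch there is a non-zero equivariant section $s$ of $q^*A \otimes U^*$, with $A$ a line bundle of degree $\ell_0-g+1$. Its values span $U^*$, by irreducibility.

For $w \neq 1$, the section $s - w \cdot s$ is therefore non-zero, and it vanishes at the fixed points of $w$. So $w$ has at most $|W| \deg A$ fixed points. Summing over $w$ gives $\frac12 |W| \deg \Delta < |W|^2 \deg A$, a contradiction.
\end{proof}

\begin{remark}
For a smooth cameral curve in the total space of $A \otimes \hh$, the sheaf $q_*\Oo$ is the sum of the bundles $A^{-j}$ tensored with the graded pieces of the coinvariant algebra. Hence $\ell = 2g-2+\deg A$. For $A = K_C$ this is at least $m(g)$ when $g \geq 4$.
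\end{remark}

Observe that $m(g) \geq 2g+2$ and $m(g) \geq 3$.

\begin{lemma} \label{lm product}
Assume that $\ell \geq m(g)$, and let $U$ be faithful and irreducible. The contraction $E_U \otimes E_{U^*} \to Q$ is surjective, and its kernel $N$ satisfies $\mm(N) \geq \ell + 2g-2$. If $A$ is a line bundle with $\deg A \leq \ell - 2g$ and $\deg A < \ell$, then
\[
H^0(E_U) \otimes H^0(E_{U^*} \otimes A^{-1}) \longrightarrow H^0(Q \otimes A^{-1})
\]
is surjective.
\end{lemma}

\begin{proof}
At a branch point, $U_j \neq 0$ for some $j<m$, and its pairing with $(U^*)_{m-j}$ yields a generator of $Q$. By \eqref{eq inclusion}, $N$ contains $E_{\mathrm{End}_0 U} \otimes K_C$ with full rank, and $\mathrm{End}_0 U$ has no trivial summand. This bounds $\mm(N)$. The last claim follows from Lemma \ref{lm butler} and $H^1(N \otimes A^{-1}) = 0$.
\end{proof}

In particular, $\deg Q \geq 2\ell$.

\subsection{Prymian integrable systems}
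\label{sc systems}

The Prym variety of the cover is $P = ((\Jac \wC \otimes \Lambda)^W)^0$. Its cotangent space is $\Hom_W(\Lambda, H^0(K_{\wC}))$, which the form $(\,,)$ identifies with
\[
V := H^0(E), \qquad E := E_\hh .
\]
For $\lambda \in \Lambda$ we have the Abel--Prym map
\begin{equation} \label{eq abel}
a_\lambda : \wC \longrightarrow P, \qquad z \longmapsto |W| \sum_{w \in W} [wz] \otimes w\lambda ,
\end{equation}
which satisfies $a_\lambda^* s = |W|^2 (s,\lambda)$ for $s \in V$.

An \emph{integrable system} is a proper submersion $X \to B$ onto a connected manifold, where $X$ has a holomorphic symplectic form $\Omega$ and the fibres are Lagrangian abelian varieties. We say that it is \emph{Prymian of type} $(W,\Lambda)$ if we are given a smooth family $\pi : \Sigma \to B$ of $W$-covers $\Sigma_b \to C_b$ such that $X$ is a torsor under a family isogenous to the relative Prym variety. We write $\Cc = \Sigma/W$.

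Contraction with $\Omega$ gives an isomorphism
\[
\theta : T_bB \longrightarrow V_b ,
\]
and we often write $u$ for $\theta(u)$. We call two systems over $B$ \emph{isogenous} if they have the same curves and the same $\theta$.

Any $2$-form $\tau$ on $\Sigma$ has a \emph{leading term} $T_bB \to H^0(K_{\Sigma_b})$, sending $u$ to $\tau(\tilde u, \cdot)|_{\Sigma_b}$ for local lifts $\tilde u$. The following form is essentially the one considered in \cite{HM1}.

\begin{lemma} \label{lm sigma}
There is a unique equivariant $\hh$-valued $2$-form $\sigma$ on $\Sigma$ with leading term $\theta$, and it is closed. If the data are algebraic, so is $\sigma$. If, further, $\Omega$ extends holomorphically to a smooth compactification of $X$, then $\sigma$ extends holomorphically to every smooth compactification of $\Sigma$.
\end{lemma}

\begin{proof}
An equivariant form with zero leading term is a section of $\pi^*\Omega^2_B \otimes \hh$. It is constant on the fibres and takes values in $\hh^W = 0$. This proves uniqueness.

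For existence, choose a local section of $X$, so that the relative Prym variety maps to $X$. Define a form by prescribing its pairing with $\lambda$ to be $|W|^{-2} a_\lambda^*\Omega$, for $\lambda$ in a basis of $\Lambda$, and average it over $W$. In the algebraic case, $X$ has a section after an \'etale base change, finite over a dense open set. The last claim holds because holomorphic forms on smooth projective varieties pull back under rational maps, and holomorphicity can be tested after a generically finite dominant pull-back.
\end{proof}

Let $\kappa : T_bB \to H^1(T_{\Sigma_b})^W = H^0(Q)^*$ be the Kodaira--Spencer map. Choose lifts $u_j, v_j$ of $u,v \in T_bB$ over an open cover of $\Sigma_b$. Then
\begin{equation} \label{eq cech}
\sigma(u_j,v_j) - \sigma(u_k,v_k) = \theta(u)(v_j - v_k) - \theta(v)(u_j-u_k).
\end{equation}
Therefore
\begin{equation} \label{eq symmetry}
\kappa(u)\, \theta(v) = \kappa(v)\, \theta(u) \quad \text{in } H^1(\Oo_{\Sigma_b}) \otimes \hh .
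\end{equation}
By Serre duality, $c(u,v,w) := \langle \kappa(u), (v,w) \rangle$ is symmetric in its three arguments. This is the cubic of \cite{DM}.

\section{The local structure of Prymian systems}
\label{sc local}

\subsection{The Kodaira--Spencer map}

In this section we solve \eqref{eq symmetry}. Until Section \ref{sc double} we assume that $r \geq 2$, that all the covers have level $\ell \geq m(g)$, and that the system is not isotrivial, so that $\kappa$ is not identically zero. We fix $b \in B$ and write $C = C_b$.

\begin{lemma} \label{lm irreducible}
The complex representation $\hh$ is irreducible.
\end{lemma}

\begin{proof}
Write $\hh = \bigoplus U^i$ with $U^i$ irreducible. The summands are Galois conjugate, hence all faithful. Let $u \in H^0(E_{U^i})$ and $v \in H^0(E_{U^j})$ with $i \neq j$. The two sides of \eqref{eq symmetry} lie in different summands, so both vanish. Thus $\kappa(u)$ annihilates the image of $H^0(E_{U^j}) \otimes H^0(E_{(U^j)^*})$, which is all of $H^0(Q)$ by Lemma \ref{lm product}. If there were two or more summands, $\kappa$ would vanish for every $b$.
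\end{proof}

\begin{lemma} \label{lm e}
There exists $e \in H^0(E \otimes Q)^*$ with $\langle \kappa(u), \phi \rangle = e(u \otimes \phi)$ for all $u \in V$ and $\phi \in H^0(Q)$.
\end{lemma}

\begin{proof}
The map $V \otimes H^0(Q) \to H^0(E \otimes Q)$ is surjective with kernel $H^0(M_E \otimes Q)$, and we must show that $\kappa$ vanishes on this kernel. Consider
\[
H^0(M_E \otimes E) \otimes V \longrightarrow H^0(M_E \otimes E \otimes E) \longrightarrow H^0(M_E \otimes Q).
\]
The first map is surjective by Lemma \ref{lm butler}, since $\mm(M_E \otimes E) > 2g$. So is the second, since $\mm(M_E \otimes N) > \ell + 2g-4$ by Lemma \ref{lm product}.

An element of $H^0(M_E \otimes E)$ is a tensor $\sum u_j \otimes v_j$ which vanishes as a section of $E \otimes E$. For $w \in V$, the symmetry of $c$ gives
\[
\sum_j \langle \kappa(u_j), (v_j,w) \rangle = \Big\langle \kappa(w), \sum_j (u_j,v_j) \Big\rangle = 0. \qedhere
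\]
\end{proof}

Consider now the morphism
\[
\delta : \textstyle\bigwedge^2 E \otimes E \longrightarrow E \otimes Q, \qquad u \wedge v \otimes w \longmapsto u \otimes (v,w) - v \otimes (u,w).
\]
It is induced by the map $\delta_0 : \Xi \to \hh$ given by the same formula, where $\Xi := \bigwedge^2 \hh \otimes \hh$.

\begin{lemma} \label{lm kernel}
The kernel $R$ of $\delta$ satisfies $H^1(R) = 0$.
\end{lemma}

\begin{proof}
We show that every morphism $f : R \to K_C$ vanishes. Write $\ker \delta_0 = \Xi^W \oplus \Xi'$, where $\Xi'$ has no invariants. By \eqref{eq inclusion}, $R$ contains
\[
(\Xi^W \otimes K_C^3) \oplus (E_{\Xi'} \otimes K_C^2)
\]
with full rank. The second summand has $\mm \geq \ell + 4g-4 > 2g-2$, so $f$ vanishes on it. Hence $f$ is the contraction with a section $t$ of $(\Xi^W)^* \otimes K_C^{-2}$. Since $\deg K_C^{-2}(-\Delta) = -\deg Q < 0$, it is enough to prove that $t$ vanishes at each branch point.

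The value of $t$ at a branch point is a $W$-invariant linear form $\tau$ on $\Xi$. Let $\hh' = \bigoplus_{j<m} \hh_j$, which is non-zero. Let $\Xi_1 \subset \Xi$ be spanned by the tensors with at least one factor in $\hh'$.

We claim that $\tau$ vanishes on $\Xi_1 \cap \ker\delta_0$. By averaging, it suffices to consider an element $\zeta$ fixed by the stabilizer. It is a sum of tensors in $\hh_{j_1} \wedge \hh_{j_2} \otimes \hh_{j_3}$, where $j_1+j_2+j_3$ is a multiple of $m$ smaller than $3m$. So $\zeta z^{2m} (dz/z)^3$ is a local section of $R$. Its image under $f$ is a non-zero constant times $t(\zeta)\, dx^3/x$. As this is regular, $\tau(\zeta) = 0$.

By the claim, $\tau = a \circ \delta_0$ on $\Xi_1$ for some $a \in \hh^*$. Define an equivariant skew bracket on $\hh$ by $([u,v],w) = \tau(u \wedge v \otimes w)$. Then
\[
[y,v] = a(y)v - a(v)y \qquad \text{for } y \in \hh',\ v \in \hh .
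\]
The linear form $u \mapsto \mathrm{tr}\,[u,\cdot\,]$ is invariant, hence zero. On $\hh'$ it equals $(r-1)a$. So $a$ vanishes on $\hh'$, and $[y,v]$ is a multiple of $y$.

By equivariance, the same holds for $y$ in any $W$-translate of $\hh'$. If $y$ and $y'$ lie in two such translates, then $[y,y']$ is a multiple of both. It vanishes if they are independent, and also if they are dependent, by skew-symmetry. The translates span $\hh$, so $\tau = 0$.
\end{proof}

We call $x_i \in \Delta$ a \emph{reflection point} if $\dim \hh' = 1$. As $\hh$ is real, the stabilizer is then generated by a reflection of order two. Near such a point $E$ has a basis
\[
e_1 = h_1\, dz, \qquad e_j = h_j\, z\, dz \quad (2 \leq j \leq r),
\]
with $(h_j)$ orthonormal. In this basis the $Q$-valued form is $\mathrm{diag}(1,x,\dots,x)\, dz^2$. For a section $u$ of $E$, we denote by $\alpha_i(u)$ its coefficient of $e_1$ at $x_i$.

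\begin{proposition} \label{pr KS}
There are unique constants $c_i$, indexed by the reflection points, such that
\[
\langle \kappa(u), \phi \rangle = \sum_i c_i\, \alpha_i(u)\, \phi(x_i), \qquad u \in V, \ \phi \in H^0(Q).
\]
\end{proposition}

\begin{proof}
By the symmetry of $c$, the form $e$ vanishes on $\delta(\bigwedge^2 V \otimes V)$. By Lemmas \ref{lm butler} and \ref{lm kernel}, this space is $H^0(\mathrm{Im}\, \delta)$. Since $H^1(\mathrm{Im}\, \delta) = 0$, $e$ comes from a unique linear form on $H^0(\coker \delta)$.

The form on a fibre of $E$ has rank $r$ outside $\Delta$, and rank $\dim \hh'$ on $\Delta$. Where this rank is at least two, $\delta$ is surjective: given $u$, choose $w$ orthogonal to $u$ and outside the radical, and then $v$ with $(v,w) \neq 0$. At a reflection point, the image of $\delta$ is generated by $x e_1, e_2, \dots, e_r$. So $\coker \delta$ has length one there, and the quotient map is $u \otimes \phi \mapsto \alpha_i(u) \phi(x_i)$.
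\end{proof}

For Hitchin systems, an expression of this kind is the residue formula of Balduzzi and Pantev \cite{balduzzi}.

\subsection{The base curve and the root system}

We now integrate Proposition \ref{pr KS} over $B$.

\begin{theorem} \label{tm local}
Consider a non-isotrivial Prymian system of type $(W,\Lambda)$, with $r \geq 2$ and level at least $m(g)$.
\begin{enumerate}
\item Locally on $B$ there is a map $x : \Sigma \to C$ to a fixed curve, unique up to $\Aut(C)$, which identifies each $C_b$ with $C$ and on whose fibres $\sigma$ vanishes.
\item The branch points $x_i(b) \in C$ are constant unless they are reflection points, in which case $dx_i$ is a multiple of $\alpha_i$.
\item There is a root system $\Phi \subset \Lambda$ spanning $\Lambda_\QQ$, with $W(\Phi) \subset W \subset \Aut(\Phi)$. The Weyl group $W(\Phi)$ is generated by the stabilizers over the non-constant branch points.
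\end{enumerate}
\end{theorem}

\begin{proof}
A lift $\hat u$ of $u \in T_bB$ to a section of $T_\Cc|_{C_b}$ assigns a relative velocity to each branch point. Consider the exact sequence
\[
0 \to H^0(T_C) \to H^0(T_C|_\Delta) \to H^1(T_C(-\Delta)) = H^0(Q)^*,
\]
whose last map is given by residues. Taking velocities identifies the lifts of $u$ with the preimages of $\kappa(u)$, up to sign. By Proposition \ref{pr KS}, there is a unique linear lift $u \mapsto \hat u$ for which the velocity is a multiple of $\alpha_i(u)$ at the reflection points and zero at the others. The $c_i$ are the unique solution of a linear system depending holomorphically on $b$. We have thus defined a holomorphic connection on $\Cc \to B$.

Lift $\hat u$ to a meromorphic section of $T_\Sigma|_{\Sigma_b}$. It is holomorphic except over the reflection points, where it has the form $u + (\gamma_i \alpha_i(u)/z + O(z))\, \partial_z$ for some constant $\gamma_i$. At $z=0$ we have $\sigma(u, \partial_z) = \alpha_i(u) h_1$. The polar part of $\sigma(\hat u, \hat v)$ is therefore
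\[
\frac{\gamma_i}{z} \big( \alpha_i(v) \alpha_i(u) - \alpha_i(u) \alpha_i(v) \big) h_1 = 0 .
\]
So $\sigma(\hat u, \hat v)$ is an equivariant holomorphic map $\Sigma_b \to \hh$, and must vanish.

Let $\Theta(u,v) \in H^0(T_{C_b})$ be the curvature of the connection. Evaluating $d\sigma = 0$ on horizontal vector fields, we get
\[
w(\Theta(u,v)) + u(\Theta(v,w)) + v(\Theta(w,u)) = 0
\]
outside the ramification, where $u,v,w$ are seen as $\hh$-valued $1$-forms. Suppose that $u$ vanishes at a point $p \notin \Delta$. As $E$ is globally generated of rank at least two, we can choose $w$ with $w(p) \notin \CC\, v(p)$. Then $\Theta(u,v)$ vanishes at $p$. Hence, for fixed $v$, the map $\Theta(\cdot,v) : V \otimes \Oo_C \to T_C$ factors through $E$. It is zero because $\mm(E) \geq 3 > \deg T_C$.

The connection is thus flat, which proves (2) and the existence part of (1). We may write $\sigma = \vartheta \wedge dx$, where the components of $\vartheta$ are generically independent on the fibres of $x$. Since there are at least two of them, $\sigma$ determines the line spanned by $dx$. This gives uniqueness.

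As $\kappa \neq 0$, some branch point is not constant. Let $\Phi$ be the set of primitive vectors of $\Lambda$ that are negated by the stabilizer of a point lying over a non-constant branch point. It is finite, non-empty and $W$-stable, so it spans $\Lambda_\QQ$. For $\alpha, \beta \in \Phi$, the vector $s_\alpha(\beta) - \beta$ lies in $\Lambda \cap \QQ\alpha = \ZZ\alpha$. Hence $\Phi$ is a root system, and (3) follows.
\end{proof}

In particular, any two components of $\sigma$ have zero wedge product, so the rank $2$ condition of \cite{HM1} holds.

\subsection{Double covers}
\label{sc double}

Let now $r=1$, so that $W = \{1,\iota\}$. The cover is given by a line bundle $\eta$ with $\eta^2 = \Oo(\Delta)$. We have $E = L := K_C \otimes \eta$ and $Q = L^2$.

Recall that $L$ satisfies $(N_1)$ if it embeds $C$ as a projectively normal curve whose ideal $I$ is generated by quadrics. This holds when $\deg L \geq 2g+2$ \cite[Theorem 4.a.1]{green}, that is, when there are at least eight branch points.

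\begin{proposition} \label{pr rank one}
If $L_b$ satisfies $(N_1)$, then $\sigma$ has rank two at every point of $\Sigma_b$.
\end{proposition}

\begin{proof}
The cubic $c$ vanishes on $V \cdot I_2 = I_3$, so it is a linear form on $H^0(L^3) = H^0(K_{\Sigma_b}^3)^-$. As products span $H^0(L^2)$, we get an anti-invariant class $e \in H^1(T_{\Sigma_b}^2)$ with $\kappa(u) = e\, \theta(u)$.

Represent $e$ by an anti-invariant cocycle $e_{jk}$ on an invariant affine cover. We can choose invariant lifts $u_j$, linear in $u$, with $u_j - u_k = e_{jk}\, \theta(u)$. By \eqref{eq cech}, the functions $\sigma(u_j,v_j)$ glue to a global function on $\Sigma_b$. It is anti-invariant, hence zero. At each point, the lifts $u_j$ therefore form an isotropic hyperplane. Finally, $\sigma$ is nowhere zero, because $V$ generates $K_{\Sigma_b} = q^*L$.
\end{proof}

\section{Algebraic systems of higher rank}
\label{sc algebraic}

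In this section we consider a non-isotrivial \emph{algebraic} Prymian system with $r \geq 2$ and level at least $m(g)$. Let $\Delta_f$ and $\Delta_m$ be the divisors of constant and non-constant branch points, which we call fixed and moving, and let $k = \deg \Delta_f$. We make two assumptions:
\begin{itemize}
\item[(a)] $\ell \geq m(g) + k$;
\item[(b)] after an \'etale base change, the map $x$ of Theorem \ref{tm local} is algebraic.
\end{itemize}
Assumption (b) is automatic if $2g-2+k>0$, in particular if $g \geq 2$. Indeed, the pointed curve $(C,\Delta_f)$ then has finitely many automorphisms, so the trivializations of the isotrivial family $(\Cc,\Delta_f)$ form a finite \'etale cover of $B$.

We freely replace $B$ by a smooth connected variety \'etale over it. So we have a morphism $x : \Sigma \to C$, and we may assume that $dx_i$ is nowhere zero for each moving point. Then $x$ is smooth outside $x^{-1}(\Delta_f)$.

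Let $F = \CC(C)$, and let $\Sigma_F$ be the generic fibre of $x$. Fixing a non-zero rational $1$-form $\xi$ on $C$, we have
\[
\sigma = \vartheta \wedge \xi,
\]
where $\vartheta$ is a closed equivariant $\hh$-valued $1$-form on $\Sigma_F$.

\subsection{Uniqueness of the two-form}

We first show that twisting by a line bundle of small degree produces no new forms of this shape.

\begin{proposition} \label{pr unique}
Let $A$ be a line bundle on $C$, of degree $2-g$ if $g \geq 2$ and of degree $2$ if $g \leq 1$. Let $\sigma'$ be an equivariant regular $2$-form on $\Sigma$ with values in $x^*A \otimes \hh$. Suppose that $\sigma' = \vartheta' \wedge \xi$ with $\vartheta'$ closed on $\Sigma_F$. Then $\sigma' = f\sigma$ for some $f \in H^0(C,A)$.
\end{proposition}

\begin{proof}
Fix $b$, and let $\theta' : V \to H^0(E \otimes A)$ be the leading term of $\sigma'$. Over a moving point, $x = z^2 + x_i(b)$ is a submersion and $\sigma'$ is divisible by $dx$. Hence the value of $\sigma'(u,\partial_z)$ at $z=0$ is $dx_i(u)$ times a fixed vector. By Theorem \ref{tm local}(2), there are elements $f_i \in A|_{x_i}$ with
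\[
\alpha_i(\theta'(u)) = f_i\, \alpha_i(u) \qquad \text{for all } u \in V .
\]

Set $A' = K_C \otimes A(\Delta_f)$. Its degree is $g+k$ if $g \geq 2$, and $2g+k$ if $g \leq 1$. By (a), Lemma \ref{lm product} applies to $A'$. So the sections $(u,w)$, for $u \in V$ and $w \in H^0(E \otimes A'^{-1})$, span
\[
H^0(Q \otimes A'^{-1}) = H^0(K_C(\Delta_m) \otimes A^{-1}).
\]
On the other hand, $(\theta'(u),w)$ is a section of $K_C(\Delta_m)$. The form on the fibre of $E$ at $x_i$ is $\alpha_i^2$, so the residue theorem gives
\[
0 = \sum_i \Res_{x_i} (\theta'(u),w) = \sum_i f_i \Res_{x_i} (u,w).
\]
By Serre duality, $(f_i)$ maps to zero in $H^1(A(-\Delta_m))$. It is therefore the restriction of some $f_b \in H^0(A)$.

Now $\theta'(u) - f_b u$ is killed by $\alpha_i$ at every moving point. Pairing with it thus defines a morphism
\[
E \longrightarrow Q(-\Delta_m) \otimes A = K_C^2(\Delta_f) \otimes A .
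\]
The target has degree $3g-2+k$ if $g \geq 2$, and $4g-2+k$ if $g \leq 1$. This is less than $\ell$, so the morphism is zero, and $\theta' = f_b\theta$.

Both $\sigma$ and $\sigma'$ vanish on the fibres of $x$, so they are determined by their leading terms. Hence $\sigma' = f\sigma$, where $f$ may depend on $b$. Since $\vartheta$ and $\vartheta'$ are closed, $df \wedge \vartheta = 0$ on the fibres of $x$. As $\vartheta$ has two independent components, $f$ does not depend on $b$.
\end{proof}

\subsection{Two-forms from the Albanese variety}

Let $\mathcal{A}$ be the generalized Albanese variety of $\Sigma_F$ \cite{serre}, \cite[Appendix A]{wittenberg}. It is a semiabelian variety over $F$ with an action of $W$. Geometrically, it is the product of the generalized Albanese varieties of the components, and it receives the zero-cycles having degree zero on each of them. Pull-back identifies its first cohomology with that of $\Sigma_F$, and its invariant forms with the logarithmic $1$-forms of $\Sigma_F$. Set
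\[
\Gg_1 := ((\mathcal{A} \otimes \Lambda)^W)^0 .
\]

\begin{lemma} \label{lm albanese}
If $\Gg_1 = 0$, then $\vartheta = dy$ for an equivariant regular map $y : \Sigma_F \to \hh$. Otherwise, there is a non-zero group $\Gg$ over $F$, either a torus or an abelian variety, and an equivariant morphism $y : \Sigma_F \to \Gg \otimes \Lambda$, such that $y^*$ is injective on the invariant forms of $\Gg$.
\end{lemma}

Here an invariant form on $\Gg$ is regarded as an $\hh$-valued form on $\Gg \otimes \Lambda$.

\begin{proof}
If $\Gg_1 = 0$, then $(H^1_{\mathrm{dR}}(\Sigma_F) \otimes \hh)^W = 0$. So $\vartheta$ is exact, and we average a primitive over $W$.

Suppose that $\Gg_1 \neq 0$. The stabilizer of a point over a moving branch point fixes pointwise a divisor of $\Sigma$ that dominates $C$. It therefore acts trivially on the algebraic closure of $F$ in $\CC(\Sigma)$. Hence $W(\Phi)$ preserves each geometric component of $\Sigma_F$.

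Since $\Lambda^{W(\Phi)} = 0$, the cycle in \eqref{eq abel} has degree zero on each component. It defines morphisms $a_\lambda : \Sigma_F \to \Gg_1$, additive in $\lambda$, with $a_{w\lambda}(wz) = a_\lambda(z)$. Together they give an equivariant morphism to $\Gg_1 \otimes \Lambda^*$. Pull-back is injective on invariant forms, since $a_\lambda^*s = |W|^2 (s,\lambda)$ as before.

Compose with an equivariant embedding $\Lambda^* \to \Lambda$. Take $\Gg$ to be the maximal abelian quotient of $\Gg_1$ if this is non-zero, and $\Gg = \Gg_1$ otherwise.
\end{proof}

\begin{lemma} \label{lm positive}
In the second case there is a vector bundle $\Ss$ on $C$, with $\mm(\Ss) \geq 2g-2$, whose generic fibre is the space of forms $y^*\omega \wedge \xi$ with $\omega$ invariant on $\Gg$, and whose sections over an open set $C_0 \subset C$ are regular $2$-forms on $x^{-1}(C_0)$.
\end{lemma}

\begin{proof}
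Choose a Galois cover $\rho : C' \to C$, with group $\Gamma$, over which $\Gg$ becomes a split torus or acquires semistable reduction. We may take the ramification indices over $\Delta_f$ to be divisible by $|W|$. The normalization $\Sigma'$ of $\Sigma \times_C C'$ is then smooth over $C'$.

Let $\mathcal{N} \to C'$ be the N\'eron model of $\Gg$, which is only locally of finite type for a torus \cite[Chapters 1 and 10]{BLR}. By the N\'eron mapping property, $y$ extends to a morphism $\Sigma' \to \mathcal{N} \otimes \Lambda$. The bundle $\mathcal{H}$ of invariant relative forms of $\mathcal{N}$ is trivial for a torus. For an abelian variety it is the Hodge bundle, which is nef \cite{griffiths}.

Local sections of $K_{C'} \otimes \mathcal{H}$ give regular $2$-forms on $\Sigma'$, and the $\Gamma$-invariant ones descend to regular forms on $\Sigma$. We set
\[
\Ss := (\rho_*(K_{C'} \otimes \mathcal{H}))^\Gamma .
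\]
This is a direct summand of $K_C \otimes (\rho_*\mathcal{H}^*)^*$. A semistable subbundle of $\rho_*\mathcal{H}^*$ of positive slope would give, by adjunction, a non-zero map from a semistable bundle of positive slope on $C'$ to $\mathcal{H}^*$. This contradicts nefness, so $\mm(\Ss) \geq 2g-2$.
\end{proof}

\subsection{The additive, multiplicative and elliptic cases}

We can now prove the classification.

\begin{theorem} \label{tm trichotomy}
Consider a non-isotrivial algebraic Prymian system with $r \geq 2$, satisfying \textup{(a)} and \textup{(b)}. After replacing $B$ by a variety \'etale over it, there are a one-dimensional connected algebraic group $\Gg$ over $\CC(C)$, an invariant form $\omega$ on $\Gg$, and an equivariant rational map $y : \Sigma \dashrightarrow \Gg \otimes \Lambda$ over $C$, such that
\[
\sigma = y^*\omega \wedge \xi .
\]
One of the following holds.
\begin{enumerate}
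\item $\Gg$ is the additive group.
\item $\Gg$ is a torus and $g \leq 1$.
\item $\Gg$ is an elliptic curve and $g \leq 1$. The rational form $\omega \wedge \xi$ has no zeros on the relatively minimal elliptic surface $S \to C$ of $\Gg$, so $S$ is a Poisson surface.
\end{enumerate}
\end{theorem}

\begin{proof}
If $\Gg_1 = 0$, Lemma \ref{lm albanese} gives case (1). Otherwise, let $\Gg$ and $\Ss$ be as in Lemmas \ref{lm albanese} and \ref{lm positive}. For $A$ as in Proposition \ref{pr unique}, every section of $\Ss \otimes A$ equals $f\sigma$ for some $f \in H^0(A)$.

If $g \geq 2$, choose $A$ of degree $2-g$ without sections. Then $H^0(\Ss \otimes A) = 0$. But $\Ss \otimes A$ has slope at least $g$, so this contradicts Riemann--Roch. Hence $g \leq 1$.

Now $\mm(\Ss \otimes A) \geq 2g$, so $\Ss \otimes A$ is globally generated. Its generic fibre is therefore spanned by $\sigma$. This shows that $\dim \Gg = 1$ and that $\sigma = y^*\omega \wedge \xi$ for some $\omega$.

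In the elliptic case, $K_S$ is pulled back from $C$. Over a small open set $C_0 \subset C$ it has a generator $f\, \omega \wedge \xi$, with $f \in F$. The pull-back of this generator under the rational map $y$ is $f\sigma$, which is thus regular on $x^{-1}(C_0)$. Since $V$ generates $E$, the function $f$ is regular on $C_0$. So $\omega \wedge \xi$ has no zeros.
\end{proof}

The three cases are modelled on Hitchin systems, Sklyanin systems and principal bundles on elliptic surfaces, respectively \cite{HM1, HM2}. We next make the first one explicit. It is the only case when $g \geq 2$.

\begin{theorem} \label{tm hitchin}
Consider a non-isotrivial algebraic Prymian system with $r \geq 2$, $g \geq 2$ and $\ell \geq m(g)+k$, or more generally a system in case \textup{(1)} above. After replacing $B$ by a variety \'etale over it, there are a finite set $\Pi \subset C$ containing $\Delta_f$, and equivariant meromorphic sections $\lambda_b$ of $q^*K_C \otimes \hh$ on $\Sigma_b$, holomorphic outside $q^{-1}(\Pi)$, with the following properties.
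\begin{enumerate}
\item $\lambda_b$ maps $\Sigma_b$ birationally onto a cameral curve in $K_C \otimes \hh$.
\item The principal part of the $1$-form $\lambda_b$ over $\Pi$ is independent of $b$, and $\theta(u) = \partial_u \lambda_b$, where the derivative is taken at fixed $x$.
\item $B$ is locally the universal deformation of the pair $(\Sigma_b \to C, \lambda_b)$, with fixed branching and fixed principal part over $\Pi$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\lambda = y\, \xi$, so that $d\lambda = \sigma$. As $y$ is regular on $\Sigma_F$, the poles of $\lambda$ lie over a finite set $\Pi$, which we enlarge to contain $\Delta_f$. Shrink $B$ so that the moving points avoid $\Pi$. The family of covers is then locally trivial near $\Pi$. The equation $d\lambda = \sigma$ says that $\partial_u\lambda_b = \theta(u)$, which is holomorphic. This proves (2).

Consider any first-order deformation of the pair as in (3). Its derivative $\dot\lambda$ at fixed $x$ is holomorphic over $\Pi$. Over a moving point, write $x = z^2 + x_i + \epsilon v_i$ and $\lambda = (y_0(z) + \epsilon y_1(z))\, dx$. Then
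\[
\dot\lambda = \big( 2z\, y_1(z) - v_i\, y_0'(z) \big)\, dz .
\]
Thus $\dot\lambda \in V$, and $\alpha_i(\dot\lambda)\, h_1 = -v_i\, y_0'(0)$.

The directions tangent to $B$ realize every element of $V$, and $\alpha_i \neq 0$ on $V$. Hence $y_0'(0) \neq 0$. It follows that $\dot\lambda = 0$ forces all $v_i = 0$, and then the deformation is trivial. So the tangent space of the deformation space injects into $V$, and $T_bB$ maps isomorphically onto it. Since $B$ is smooth, this proves (3).

Finally, $\lambda_b \neq 0$, so its values span $\hh$. No element $w \neq 1$ fixes all of them. Hence the image of $\Sigma_b$ has degree $|W|$ over $C$, which proves (1).
\end{proof}

\begin{remark}
Suppose that $W = W(\Phi)$. The basic invariants of $W$, of degrees $d_j$, send $\lambda_b$ to a point of the meromorphic Hitchin base $\bigoplus_j H^0(K_C^{d_j}(*\Pi))$, and $\Sigma_b$ is the normalization of its cameral curve. So the system is isogenous to the Prym fibration over an equigeneric stratum with fixed polar part. The open strata give the systems of \cite{bottacin, markman}, and smaller ones appear in \cite{hitchin2}. In general, $\Sigma_b/W(\Phi) \to C$ is branched only over $\Delta_f$. It is a constant cover, whose group acts by diagram automorphisms and twists the Hitchin base.
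\end{remark}

\begin{corollary} \label{co compact}
In Theorem \ref{tm trichotomy}, suppose that $\Omega$ extends holomorphically to a smooth compactification of $X$. This holds if $X$ is an open subset of a projective symplectic variety. Then we are in case \textup{(3)}, and $S$ is a K3 or abelian surface. In particular, $g \leq 1$.
\end{corollary}

\begin{proof}
By Lemma \ref{lm sigma}, $\sigma$ is holomorphic on a smooth compactification of $\Sigma$. So $\vartheta$ is holomorphic on a smooth compactification of $\Sigma_F$. A non-zero holomorphic form on a projective manifold is neither exact nor a multiple of the logarithmic derivative of a rational function. This excludes cases (1) and (2).

In case (3), some component $\Sigma \dashrightarrow S$ of $y$ is dominant, and it pulls $\omega \wedge \xi$ back to a holomorphic form. So $\omega \wedge \xi$ is holomorphic. As it has no zeros, $K_S$ is trivial.
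\end{proof}

\section{Compact systems of double covers}
\label{sc compact}

In this section we return to $r=1$ and show that compact systems arise from K3 surfaces.

Let $f : \overline{X} \to \PP^n$ be a Lagrangian fibration on a projective symplectic variety in the sense of \cite{beauville}. Thus $\overline{X}$ is normal, and its smooth locus has a symplectic form $\Omega$ that extends to a resolution. We say that $f$ is a \emph{mild Prym fibration} if there are
\begin{itemize}
\item an open set $B \subset \PP^n$ whose complement has codimension at least two,
\item a flat projective family $p : \Cc \to B$ of integral Gorenstein curves, and
\item a double cover $q : \Sigma = \mathrm{Spec}(\Oo_\Cc \oplus \eta^{-1}) \to \Cc$, with $\eta$ a line bundle, such that the curves $\Sigma_b$ are reduced and connected, and the general one is smooth,
\end{itemize}
for which $f^{-1}(B)$ contains, as a dense open subset, a torsor under the relative Prym variety $P \to B$. Here $P$ is the identity component of the kernel of $1+\iota$ on $\mathrm{Pic}^0(\Sigma/B)$.

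Set $L = \omega_{\Cc/B} \otimes \eta$, so that $\omega_{\Sigma/B} = q^*L$. We assume that
\begin{equation} \label{eq N1}
L_b \text{ is very ample for all } b \in B, \text{ and satisfies } (N_1) \text{ for general } b.
\end{equation}
This is automatic with at least eight branch points, by \cite[Theorem 1.1]{CFHR} and \cite{green}.

\subsection{The leaves are hyperplanes}

The varieties $\Cc$ and $\Sigma$ are Gorenstein, and smooth over $B$ outside codimension two. Hence they are normal. Let $\Sigma^\circ$ be the smooth locus of $\pi : \Sigma \to B$.

The torsor lies in the smooth locus of $\overline{X}$, and its fibres are Lagrangian by continuity. On it, $\Omega$ identifies $f^*T_B$ with the pull-back of $(\mathrm{Lie}\, P)^* = p_*L$. This identification is constant along the compact fibres, so it descends to $B$. In other words, $\theta$ extends to an isomorphism
\[
T_B \cong p_*L .
\]
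We get an exact sequence of vector bundles on $\Cc$,
\begin{equation} \label{eq M}
0 \to M \to p^*T_B \to L \to 0 .
\end{equation}

By Lemma \ref{lm sigma}, $\sigma$ is regular on the smooth locus of $\Sigma$. On $\Sigma^\circ$ its leading term is nowhere zero, and $\sigma \wedge \sigma = 0$ by Proposition \ref{pr rank one}. So its kernel is a regular foliation of codimension two, which $d\pi$ maps isomorphically onto $q^*M$. Each leaf is thus immersed in $\PP^n$ as a hypersurface, with tangent bundle $q^*M$ and normal bundle $q^*L$.

\begin{proposition} \label{pr hyperplanes}
Each leaf maps into a hyperplane of $\PP^n$.
\end{proposition}

\begin{proof}
The projective second fundamental forms of the leaves define an $\iota$-invariant section of $q^*(\Sym^2 M^* \otimes L)$ on $\Sigma^\circ$. By normality it extends to $\Sigma$, and it descends to $\Cc$. It suffices to prove that $H^0(\Cc, \Sym^2 M^* \otimes L) = 0$.

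From \eqref{eq M} we obtain
\[
0 \to p^*\Omega^1_B \to p^*\Sym^2\Omega^1_B \otimes L \to \Sym^2 M^* \otimes L \to 0,
\]
whose direct image is
\[
0 \to \Omega^1_B \to \Sym^2\Omega^1_B \otimes T_B \to p_*(\Sym^2 M^* \otimes L) \to \Omega^1_B \otimes R^1p_*\Oo_\Cc .
\]
The first map is multiplication by the identity of $T_B$, and it is split by contraction. Moreover,
\[
H^0(B, \Sym^2\Omega^1_B \otimes T_B) = \Hom(\Sym^2 T_{\PP^n}, T_{\PP^n}) = 0,
\]
because $T_{\PP^n}$ is semistable of positive slope. So the cokernel of the first map has no sections.

It remains to treat the last term. A general line $l \subset \PP^n$ lies in $B$, and $p^{-1}(l)$ is a normal surface. The bundle $p_*\omega_{\Cc/B}|_l$ contains, with full rank, the direct image of the relative canonical bundle of a resolution. It is therefore nef, by \cite{fujita}. As $T_B|_l$ is ample,
\[
\Omega^1_B \otimes R^1p_*\Oo_\Cc = (T_B \otimes p_*\omega_{\Cc/B})^*
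\]
has no sections on $l$. Hence it has none on $B$.
\end{proof}

\subsection{Recovering the K3 surface}

The hyperplanes of Proposition \ref{pr hyperplanes} sweep out a surface in the dual projective space, which will be the quotient of the K3 surface.

\begin{theorem} \label{tm MT}
Let $\overline{X} \to \PP^n$ be a mild Prym fibration whose covers have at least eight branch points, or more generally satisfy \eqref{eq N1}. Then there are a K3 surface $S$ with at most rational double points, an anti-symplectic involution of $S$ with quotient $Y$, and a very ample divisor $D$ on $Y$, such that $\PP^n = |D|$. The curves $C_b$ are the members of $|D|$, the curves $\Sigma_b$ are their preimages in $S$, and $\sigma$ is the pull-back of a symplectic form on $S$.

In particular, $\overline{X}$ is birational to a torsor under the Markushevich--Tikhomirov Prym fibration of $(S,D)$.
\end{theorem}

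\begin{proof}
Let $\psi : \Cc \to \check\PP^n$ send a point of $C_b$ to the hyperplane through $b$ with tangent space $M$. By the Euler sequence,
\[
\psi^*\Oo(1) = L \otimes p^*\Oo(-1),
\]
and $\psi$ embeds $C_b$ by $|L_b|$ in the hyperplane $H_b \subset \check\PP^n$ dual to $b$.

By Proposition \ref{pr hyperplanes}, $\psi \circ q$ is constant on the leaves. So the closure $Y$ of the image of $\psi$ has dimension at most two. It contains curves spanning different hyperplanes, so it is a non-degenerate surface.

The incidence variety $\overline{I} = \{(y,b) : y \in H_b\} \subset Y \times \PP^n$ is a $\PP^{n-1}$-bundle over $Y$. Let $I$ be its part over $B$, which is integral of dimension $n+1$. The map $(\psi,p) : \Cc \to I$ is a closed embedding, hence an isomorphism. Every hyperplane of $\PP^n$ meets $B$, so $\psi : \Cc \to Y$ is smooth and surjective. Thus $Y$ is normal and Gorenstein, and $C_b = Y \cap H_b$.

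By adjunction in $Y \times B$, we have $\omega_{\Cc/B} = \psi^*(K_Y(1)) \otimes p^*\Oo(1)$. Therefore
\[
\eta = L \otimes \omega_{\Cc/B}^{-1} = \psi^*K_Y^{-1} .
\]
The fibres of $\overline{I} \to \PP^n$ are curves, so $\overline{I} \setminus I$ has codimension at least two. The section of $\eta^2$ defining $\Sigma$ is then pulled back from a section of $K_Y^{-2}$. Let $S \to Y$ be the corresponding double cover. Then $\Sigma = \Cc \times_Y S$, the surface $S$ is normal and connected, and $K_S$ is generated by an anti-invariant form $\Omega_S$.

The variety $\Sigma$ is the complement of a set of codimension at least two in a $\PP^{n-1}$-bundle over $S$. So $\sigma$ is pulled back from the smooth locus of $S$, and is a non-zero multiple of the pull-back of $\Omega_S$. By Lemma \ref{lm sigma}, $\Omega_S$ extends holomorphically to a resolution of $S$. Hence $S$ has rational double points, and it is a K3 or abelian surface.

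Take $\Oo_Y(D) = \Oo_Y(1)$, and consider
\[
0 \to \Oo_Y \to \Oo_Y(1) \to L_b \to 0 .
\]
The linear forms on $\check\PP^n$ surject onto $H^0(L_b)$. Hence they form the complete linear system $|D|$, and $H^1(\Oo_Y)$ injects into $H^1(\Oo_Y(1))$.

Suppose that $S$ were abelian. Then $H^1(\Oo_Y(1))$ would vanish, being a summand of the first cohomology of an ample line bundle on $S$. But an anti-symplectic involution has eigenvalues $1$ and $-1$ on $H^1(\Oo_S)$, so $H^1(\Oo_Y) \neq 0$. This contradiction shows that $S$ is a K3 surface.
\end{proof}

\end{document}
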